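\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\SoS}{\mathrm{SoS}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sd}{\mathbin{\triangle}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\title{Nearly tight Sum-of-Squares lower bounds for colouring graphs without short odd cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Sum-of-Squares (SoS)/Lasserre hierarchy needs $\Omega(g/\log^3 N)$ levels to refute the $3$-colourability of \emph{any} graph with $N$ vertices and no odd cycle shorter than $g$. The same bound holds for homomorphisms to every fixed non-bipartite graph.

We apply this to Schrijver graphs, whose chromatic number is forced by the Borsuk--Ulam theorem. For every fixed chromatic number we determine, up to logarithmic factors, the level at which SoS refutes their $3$-colourability. This shows that the general bound is nearly tight. We also obtain explicit graphs of chromatic number $\Omega(\log N/\log\log N)$ that polylogarithmically many levels accept as $3$-colourable. To our knowledge, earlier SoS lower bounds for colouring $3$-colourable graphs were stated only for a constant number of colours.
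\end{abstract}

\section{Introduction}

The subject of this paper is \emph{approximate graph colouring}: given a graph $G$ with $N$ vertices, distinguish between
$$\chi(G)\le 3 \qquad\text{and}\qquad \chi(G)>q.$$
In the more general \emph{approximate graph homomorphism} problem, the first alternative is that $G$ has a homomorphism to a fixed non-bipartite graph $H$, for example a long odd cycle.

The best algorithms for approximate colouring rely on semidefinite programming. The Sum-of-Squares (SoS)/Lasserre hierarchy~\cite{Las,Par} provides a relaxation of size $N^{O(r)}$ at each level $r$. Following Karger, Motwani and Sudan~\cite{KMS98}, a long line of work has combined the first few levels with combinatorial arguments. Its latest steps reach $q=O(N^{0.19539})$~\cite{BHL}, $q=O(N^{4/23})$~\cite{Ana} and $q=O(N^{0.1537})$~\cite{DKYY}. The limit of any rounding procedure is the integrality gap: how large can $\chi(G)$ be if level $r$ does not refute the $3$-colourability of $G$?

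For the basic relaxation the answer is polynomial in $N$~\cite{KMS98,FLS}. Much less is known at higher levels. Kauers, O'Donnell, Tan and Zhou~\cite{KOTZ} showed that the standard gap instances, the Frankl--R\"odl graphs, are refuted in degree~$4$. They pointed out that nothing known at the time prevented degree $4$ from refuting every graph of chromatic number greater than $5$. Tulsiani~\cite{Tul} proved large SoS gaps for the chromatic number, but with more than three colours in the relaxation. As Ciardo and \v{Z}ivn\'y~\cite{CZ} note, the results of~\cite{KMS18,GS} imply that polynomially many levels are needed for every \emph{constant} $q$. Recent preprints of Fei, Minzer and Wang~\cite{FMW} and of OpenAI~\cite{OAI} give NP-hardness, again for constant $q$. For general $H$, Brakensiek and Guruswami~\cite{BG} conjectured NP-hardness for every constant $q\ge\chi(H)$. It is shown in~\cite{CZ} that the basic relaxation fails on these problems, even together with linear Diophantine equations.

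A related question comes from proof complexity. The theorems of Lov\'asz~\cite{Lov} and Schrijver~\cite{Schr} bound chromatic numbers from below by topology, and Istrate and Cr\u{a}ciun~\cite{IC} proposed such statements as candidates for hard formulas. Subsequent work found short proofs in Frege-type systems in some ranges of the parameters~\cite{ABBCI,IBC}. We are not aware of earlier bounds on their SoS degree beyond the basic relaxation. For the weaker Nullstellensatz system, Romero and Tun\c{c}el~\cite{RT} proved a degree lower bound for every graph in terms of its girth. The girth of a graph that is not $3$-colourable is $O(\log N)$. Its \emph{odd girth}, the length of a shortest odd cycle, can be of order $\sqrt N$.

\paragraph*{Our Results.}
The first result (Theorem~\ref{thm:main}) says that large odd girth alone defeats the hierarchy. If $H$ is a fixed non-bipartite graph and $G$ has odd girth $g$, then SoS needs
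$$\Omega\left(\frac{g}{\log^3 N}\right)$$
levels to refute the existence of a homomorphism from $G$ to $H$. No symmetry, sparsity or expansion of $G$ is assumed. For $H=K_2$ the situation is quite different, since the first level refutes the $2$-colourability of an odd cycle of any length.

The second result (Theorem~\ref{thm:schrijver}) concerns the Schrijver graph on the stable $k$-subsets of a cycle of length $2k+t$, which has chromatic number $t+2$. For fixed $t\ge2$, the level needed to refute its $3$-colourability lies between $\Omega(k/\log^3k)$ and $k+3$. Thus Schrijver's theorem has no low-degree SoS proof, even when its conclusion is weakened to $\chi\ge4$, and the first result is tight up to the logarithms. Letting $t$ grow, we get explicit graphs that pass level $r$ and have chromatic number
$$\Omega\left(\frac{\log N}{\log r+\log\log N}\right)$$
(Corollary~\ref{cor:gap}). The corollary also gives a polynomial lower bound on the level for every case of the Brakensiek--Guruswami conjecture. All these bounds are unconditional and use no PCP construction. We do not obtain a polynomial gap.

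The proof starts from the equations $x_u+x_v=1 \pmod 2$, which say that $G$ is bipartite. We choose a family of sparse cuts, give each cut a new bit, and add this bit to the equation of every edge in the cut. The new system is as unsatisfiable as the old one. However, any derivation that adds up a whole odd cycle must pass through an equation with many of the new bits, and so the argument of Grigoriev~\cite{Gri} and Schoenebeck~\cite{Scho} yields an SoS solution. We then read the two colours as antipodal points of a circle. A cut whose bit equals $1$ causes a half turn, and we spread this half turn over a neighbourhood of the cut. Adjacent vertices now receive almost antipodal points, which gives a homomorphism to an odd cycle. Transferring an SoS solution through such a local map is a standard step~\cite{Tul}.

\section{The Sum-of-Squares hierarchy for graph homomorphisms}

All graphs are finite and simple, and logarithms are natural. Let $G=(V,E)$ and $H$ be graphs, and let $\Omega$ be the set of all maps $\sigma:V\to V(H)$. A function on $\Omega$ \emph{depends only on} $U\subseteq V$ if it is determined by $\sigma|_U$. It is an \emph{$r$-junta} if this holds for some $U$ with $|U|\le r$. We say that $\sigma$ is \emph{proper on $U$} if $\sigma|_U$ is a homomorphism from $G[U]$ to $H$. As in Kurpisz, Lepp\"anen and Mastrolilli~\cite{KLM}, we write the hierarchy with one real weight, possibly negative, for each assignment.

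\begin{definition}\label{def:sos}
For $r\ge1$, the relaxation $\SoS_r(G,H)$ is the set of $y\in\R^\Omega$ such that
\begin{align}
\sum_\sigma y_\sigma&=1,\label{eq:sum}\\
\sum_\sigma y_\sigma\, p(\sigma)^2&\ge0,\label{eq:psd}\\
\sum_\sigma y_\sigma\, f(\sigma)&=0.\label{eq:con}
\end{align}
Here $p$ ranges over the linear combinations of $r$-juntas. The function $f$ ranges over those that, for some $U$ with $|U|\le2r$, depend only on $U$ and vanish whenever $\sigma$ is proper on $U$. The \emph{SoS rank} $\rho(G,H)$ is the least $r$ with $\SoS_r(G,H)=\emptyset$, or $\infty$ if there is no such $r$.
\end{definition}

This is the usual relaxation of degree $2r$ for the system
$$z_{v,a}^2=z_{v,a},\qquad z_{v,a}z_{v,b}=0\ \ (a\ne b),\qquad \sum_a z_{v,a}=1,\qquad z_{u,a}z_{v,b}=0\ \ (uv\in E,\ ab\notin E(H)).$$
Indeed, a pseudo-expectation for this system is a linear functional on the span of the $2r$-juntas, and every such functional is given by some weights $y$. The functions in~\eqref{eq:con} are spanned by the indicators of assignments to at most $2r$ vertices that violate an edge.

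A solution at level $r$ is also a solution at every lower level. Restricting the assignments gives a solution for every subgraph of $G$. Composing them with a homomorphism $H\to H'$ gives a solution for $(G,H')$.

\subsection{Random partitions that rarely divide a ball}

Let $G$ be connected, let $d$ be its shortest path metric, and let $B(v,w)=\{u: d(u,v)\le w\}$. We use the random partition of Miller, Peng and Xu~\cite{MPX}. Given a \emph{scale} $s>0$, draw independent exponential variables $X_c$ of mean $1$, one for each $c\in V$. Assign every vertex $v$ to the $c$ that maximizes $sX_c-d(v,c)$, which is almost surely unique. The vertices assigned to the same $c$ form a \emph{cluster}. The following properties are essentially in~\cite{MPX,MPVX}, and we include a proof in Appendix~\ref{app}.

\begin{lemma}\label{lem:mpx}
In the random partition of scale $s$, two vertices of the same cluster have distance at most $2s\max_cX_c$. For all $v\in V$ and $w\ge0$, the expected number of clusters that meet $B(v,w)$ is at most $e^{2w/s}$.
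\end{lemma}

\section{A lower bound for all graphs of large odd girth}

In this section we construct a solution to the relaxation from the absence of short odd cycles.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $H$ contain a cycle of odd length $\ell$, and let $r\ge1$. If $G$ has $N\ge2$ vertices and odd girth
\begin{equation}\label{eq:girth}
g\ \ge\ C\,\ell\, r\log(2r)\log^2N,
\end{equation}
then $\SoS_r(G,H)\neq\emptyset$. In particular, $\rho(G,H)=\Omega\big(g/(\ell\log^3N)\big)$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

A bipartite graph has a homomorphism to $H$, so we assume that $G$ is not bipartite. Then $g\le N$. The last assertion follows from the first: either $\rho=\rho(G,H)>N\ge g$, or~\eqref{eq:girth} fails for $r=\rho$ and $\log(2\rho)\le2\log N$.

For the first assertion we may take $H$ to be the cycle of length $\ell$. We may also assume that $G$ is connected, because joining its components by bridges creates no cycle. By taking $C$ large in~\eqref{eq:girth}, we may assume that $r\le N$ and that $N$ exceeds any given absolute constant.

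Let $m$ be the least positive integer with $2^m\ge192\,r(m+1)$, and put
$$h=2^m,\qquad J=\lceil6\log N\rceil,\qquad M=16rJ,\qquad w=\ell J,\qquad R=48\,hw\log N.$$
By minimality $m=O(\log(2r))$ and $h=O(r\log(2r))$. For $C$ large enough we therefore have $m+1\le N$ and
\begin{equation}\label{eq:R}
g>4R.
\end{equation}

We call $S\subseteq V$ \emph{even} if $|S|$ is even. An \emph{$S$-join} is a set of edges whose vertices of odd degree are exactly those of $S$. For even $S$, let $\tau(S)$ be the least size of an $S$-join. If the vertices of $S$ are paired up in any way, then $\tau(S)$ is at most the sum of the distances within the pairs, because the symmetric difference of the shortest paths is an $S$-join. The next lemma is the only place where~\eqref{eq:R} is used.

\begin{lemma}\label{lem:parity}
If $S,S'$ are even and $\tau(S),\tau(S')\le R$, then $\tau(S\sd S')\equiv\tau(S)+\tau(S')\pmod2$.
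\end{lemma}
\begin{proof}
Let $F,F',F''$ be smallest joins for $S$, $S'$ and $S\sd S'$. Since $F\sd F'$ is an $(S\sd S')$-join, $|F''|\le2R$. The edge set $F\sd F'\sd F''$ has all degrees even, so it is an edge-disjoint union of cycles. It has at most $4R<g$ edges, so each of these cycles is even. Hence $|F|+|F'|+|F''|$ is even.
\end{proof}

\paragraph*{The cuts.}
A set $A$ \emph{splits} a set $B$ if $B\cap A$ and $B\setminus A$ are both nonempty. We first find one random set that rarely splits a given ball of radius $w$, but often meets $S$ in an odd number of vertices when $\tau(S)$ is large. Estimating the cost of a matching from a hierarchy of random partitions is a familiar idea in embeddings of the earth mover distance~\cite{Cha}. We use it modulo $2$.

\begin{lemma}\label{lem:one}
There is a random set $A\subseteq V$ such that
\begin{enumerate}
\item[(a)] for every $v\in V$, the probability that $A$ splits $B(v,w)$ is at most $1/(96r)$;
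\item[(b)] for every even $S$ with $|S|\le2r$ and $\tau(S)>R$, the probability that $|A\cap S|$ is odd is at least $1/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take independent random partitions $\mathcal P_0,\dots,\mathcal P_m$, where $\mathcal P_i$ has scale $2^{i+2}w$. Let $\mathcal Q_i$ be the common refinement of $\mathcal P_i,\dots,\mathcal P_m$, so that $\mathcal Q_i$ refines $\mathcal Q_{i+1}$. We regard clusters of different $\mathcal Q_i$ as different objects. Mark every cluster of $\mathcal Q_i$ with probability $2^{i-1}/h$, all independently. Let $A$ consist of the vertices that lie in an odd number of marked clusters.

(a) Let $\nu_i$ be the number of clusters of $\mathcal Q_i$ that meet $B=B(v,w)$. It is at most the product of the corresponding numbers for $\mathcal P_i,\dots,\mathcal P_m$. By independence and Lemma~\ref{lem:mpx},
$$\E\,\nu_i\le\prod_{j=i}^m\exp(2^{-j-1})\le\exp(2^{-i})\le1+2^{1-i}.$$
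No cluster of $\mathcal Q_i$ splits $B$ if $\nu_i=1$, and $\nu_i$ of them do otherwise. In both cases the number is at most $2(\nu_i-1)$. If $A$ splits $B$, then so does some marked cluster. This has probability at most
$$\sum_{i=0}^m\frac{2^{i-1}}{h}\cdot2\cdot2^{1-i}=\frac{2(m+1)}h\le\frac1{96r}.$$

(b) With probability at least $1-N(m+1)N^{-3}\ge 9/10$, all the exponential variables are at most $3\log N$. Fix partitions for which this holds. By Lemma~\ref{lem:mpx}, distances within a cluster of $\mathcal Q_i$ are at most $2^i\Delta$, where $\Delta=24w\log N$. Note that $R=2h\Delta$. Let $o_i$ be the number of clusters of $\mathcal Q_i$ that contain an odd number of vertices of $S$. We claim that
\begin{equation}\label{eq:odd}
\sum_{i=0}^m2^io_i\ge h.
\end{equation}
This is clear if $o_m\ge1$, so suppose that $o_m=0$. For $i=0,1,\dots,m$ in turn, pair up as many unpaired vertices of $S$ as possible inside each cluster of $\mathcal Q_i$. Exactly $o_i$ vertices are unpaired after step $i$, so all are paired at the end. Step $0$ forms at most $r\le h$ pairs, and step $i+1$ forms at most $o_i/2$ pairs. Hence
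$$2h\Delta<\tau(S)\le h\Delta+\sum_{i=0}^{m-1}\frac{o_i}2\,2^{i+1}\Delta,$$
which proves~\eqref{eq:odd}.

Modulo $2$, the size of $A\cap S$ is the number of marked clusters that contain an odd number of vertices of $S$. Taking the expectation over the marks gives
$$\E\,(-1)^{|A\cap S|}=\prod_{i=0}^m\left(1-\frac{2^i}h\right)^{o_i}\le e^{-1}.$$
Altogether $|A\cap S|$ is odd with probability at least $\frac9{10}\cdot\frac{1-e^{-1}}2>\frac14$.
\end{proof}

Independent copies of $A$ handle all balls and all sets $S$ at once. For $A_1,\dots,A_M\subseteq V$ write
$$\Lambda(v)=\{j: A_j\text{ splits }B(v,w)\},\qquad Z(S)=\{j:|A_j\cap S|\text{ is odd}\}.$$
Observe that $Z(S\sd S')=Z(S)\sd Z(S')$.

\begin{lemma}\label{lem:cuts}
There are sets $A_1,\dots,A_M\subseteq V$ such that
\begin{enumerate}
\item[(a)] $|\Lambda(v)|\le J$ for every $v\in V$;
\item[(b)] every even $S$ with $|S|\le2r$ and $|Z(S)|\le2rJ$ has $\tau(S)\le R$.
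\end{enumerate}
\end{lemma}
\begin{proof}
Draw the sets independently according to Lemma~\ref{lem:one}. For a fixed vertex $v$,
$$\Pr\big[|\Lambda(v)|\ge J\big]\le\binom MJ(96r)^{-J}\le\left(\frac{eM}{96rJ}\right)^J=\left(\frac e6\right)^J\le N^{-4}.$$
Now fix an even $S$ with $|S|\le2r$ and $\tau(S)>R$. Then $|Z(S)|$ is binomial with mean at least $M/4$. Since $2rJ=M/8$, Hoeffding's inequality gives
$$\Pr\big[|Z(S)|\le2rJ\big]\le e^{-M/32}=e^{-rJ/2}\le N^{-3r}.$$
There are at most $N^{2r}$ such sets $S$. So (a) or (b) fails with probability at most $N^{-3}+N^{-r}<1$.
\end{proof}

\paragraph*{The signed measure.}
Fix sets as in Lemma~\ref{lem:cuts}. We introduce a bit $x_v$ for each vertex and a bit $b_j$ for each set $A_j$. A pair $\alpha=(S,T)$ with $S\subseteq V$ and $T\subseteq\{1,\dots,M\}$ indexes the character
$$\psi_\alpha(x,b)=(-1)^{\sum_{v\in S}x_v+\sum_{j\in T}b_j}.$$
We add pairs by taking symmetric differences, so that $\psi_\alpha\psi_\beta=\psi_{\alpha+\beta}$. Call $(S,T)$ \emph{short} if $S$ is even, $\tau(S)\le R$ and $T=Z(S)$. Define
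$$\lambda(x,b)=2^{-N-M}\sum_{(S,T)\text{ short}}(-1)^{\tau(S)}\psi_{(S,T)}(x,b),\qquad L(f)=\sum_{x,b}\lambda(x,b)f(x,b).$$
By orthogonality of characters,
\begin{equation}\label{eq:L}
L(\psi_{(S,T)})=\begin{cases}(-1)^{\tau(S)}&\text{if $(S,T)$ is short,}\\0&\text{otherwise.}\end{cases}
\end{equation}
In particular $L(1)=1$.

For $U\subseteq V$ let $\Lambda(U)=\bigcup_{v\in U}\Lambda(v)$. A pair $(S,T)$ is \emph{$U$-local} if $S\subseteq U$ and $T\subseteq\Lambda(U)$. A function of $(x,b)$ is \emph{$U$-local} if it depends only on the $x_v$ with $v\in U$ and the $b_j$ with $j\in\Lambda(U)$. Such a function is a linear combination of the characters of $U$-local pairs.

\begin{lemma}\label{lem:closure}
Let $\alpha$ and $\beta$ be short, and let $\alpha+\beta$ be $U$-local with $|U|\le2r$. Then $\alpha+\beta$ is short and $L(\psi_{\alpha+\beta})=L(\psi_\alpha)L(\psi_\beta)$.
\end{lemma}
\begin{proof}
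Write $\alpha+\beta=(S,T)$. Then $S$ is even and $T=Z(S)$. By locality and Lemma~\ref{lem:cuts}(a), we have $|S|\le2r$ and $|T|\le2rJ$. Lemma~\ref{lem:cuts}(b) now gives $\tau(S)\le R$. The signs multiply by Lemma~\ref{lem:parity}.
\end{proof}

For an edge $uv$ put $e_{uv}=(\{u,v\},Z(\{u,v\}))$. The condition $\psi_{e_{uv}}=-1$ is the modified edge equation described in the introduction. The proof of the next lemma is the equivalence class argument of~\cite{Gri,Scho}.

\begin{lemma}\label{lem:L}
The functional $L$ has the following properties.
\begin{enumerate}
\item[(a)] If $p$ is a sum of functions, each $U$-local for some $U$ with $|U|\le r$, then $L(p^2)\ge0$.
\item[(b)] Let $uv$ be an edge of $G[U]$, where $|U|\le2r$. If $f$ is $U$-local and vanishes wherever $\psi_{e_{uv}}=-1$, then $L(f)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\mathcal D$ be the set of pairs that are $U$-local for some $U$ with $|U|\le r$, and write $p=\sum_{\alpha\in\mathcal D}p_\alpha\psi_\alpha$. For $\alpha,\beta\in\mathcal D$, let $\alpha\sim\beta$ mean that $\alpha+\beta$ is short. This relation is reflexive and symmetric. It is transitive by Lemma~\ref{lem:closure}, because $(\alpha+\beta)+(\beta+\gamma)=\alpha+\gamma$ is local to a set of at most $2r$ vertices.

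Choose a representative $\gamma_{\mathcal C}$ in each equivalence class $\mathcal C$. For $\alpha,\beta\in\mathcal C$, Lemma~\ref{lem:closure} gives $L(\psi_\alpha\psi_\beta)=L(\psi_{\alpha+\gamma_{\mathcal C}})L(\psi_{\beta+\gamma_{\mathcal C}})$. For $\alpha,\beta$ in different classes, $L(\psi_\alpha\psi_\beta)=0$ by~\eqref{eq:L}. Therefore
$$L(p^2)=\sum_{\mathcal C}\Big(\sum_{\alpha\in\mathcal C}p_\alpha L(\psi_{\alpha+\gamma_{\mathcal C}})\Big)^2\ge0.$$

(b) The pair $e=e_{uv}$ is short, and $L(\psi_e)=-1$. It is $U$-local, since a set that contains exactly one of $u,v$ splits $B(u,w)$. Let $\alpha$ be $U$-local. By Lemma~\ref{lem:closure}, $\alpha$ is short if and only if $\alpha+e$ is short, and in both cases $L(\psi_\alpha\psi_e)=-L(\psi_\alpha)$. By linearity $L(f\psi_e)=-L(f)$. The assumption on $f$ says that $f\psi_e=f$, so $L(f)=0$.
\end{proof}

\paragraph*{From bits to colours.}
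We represent the cycle $H$ on the vertex set $\Z_\ell$, with two residues adjacent when their difference is $\frac{\ell-1}2$ or $\frac{\ell+1}2$. Let
$$\phi_j(v)=\max\left\{0,\ 1-\frac{d(v,A_j)}w\right\},$$
with $\phi_j=0$ if $A_j$ is empty. Treating the bits as the integers $0$ and $1$, define
\begin{equation}\label{eq:colour}
\theta_v=x_v+\sum_{j=1}^M\big(\phi_j(v)-\mathbf 1_{A_j}(v)\big)b_j,\qquad \sigma_{x,b}(v)=\left\lfloor\frac{\ell\,\theta_v}2\right\rfloor\bmod\ell.
\end{equation}

\begin{lemma}\label{lem:colour}
The colour $\sigma_{x,b}(v)$ is a $\{v\}$-local function of $(x,b)$. If $uv\in E$ and $\psi_{e_{uv}}(x,b)=-1$, then $\sigma_{x,b}(u)$ and $\sigma_{x,b}(v)$ are adjacent in $H$.
\end{lemma}
\begin{proof}
Suppose that $j\notin\Lambda(v)$. If $B(v,w)\subseteq A_j$, then $\phi_j=\mathbf 1_{A_j}=1$ at $v$ and at all its neighbours. Otherwise $d(v,A_j)\ge w+1$, and $\phi_j=\mathbf 1_{A_j}=0$ at $v$ and at all its neighbours. In both cases $b_j$ has coefficient zero in $\theta_v$, which proves the first claim.

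The same observation shows that, for an edge $uv$, only the indices $j\in\Lambda(v)$ contribute to
$$\delta=\sum_j\big(\phi_j(u)-\phi_j(v)\big)b_j.$$
Each contributes at most $1/w$ in absolute value, so $|\delta|\le J/w=1/\ell$. By~\eqref{eq:colour},
$$\theta_u-\theta_v-\delta=x_u-x_v-\sum_j\big(\mathbf 1_{A_j}(u)-\mathbf 1_{A_j}(v)\big)b_j.$$
The right side is an odd integer exactly when $\psi_{e_{uv}}(x,b)=-1$. In that case
$$\frac{\ell\,\theta_u}2-\frac{\ell\,\theta_v}2\ \in\ \left[\frac{\ell-1}2,\frac{\ell+1}2\right]+\ell\,\Z.$$
The endpoints of the interval are consecutive integers. Hence the difference of the two floors is congruent to one of them modulo $\ell$.
\end{proof}

To finish the proof of Theorem~\ref{thm:main}, set
$$y_\sigma=\sum_{(x,b):\ \sigma_{x,b}=\sigma}\lambda(x,b).$$
For a function $f$ on $\Omega$ we have $\sum_\sigma y_\sigma f(\sigma)=L(f^*)$, where $f^*(x,b)=f(\sigma_{x,b})$. If $f$ depends only on $U$, then $f^*$ is $U$-local by Lemma~\ref{lem:colour}. Thus~\eqref{eq:sum} follows from $L(1)=1$, and~\eqref{eq:psd} follows from Lemma~\ref{lem:L}(a). It suffices to check~\eqref{eq:con} when $f$ is the indicator of an assignment to $U$ that violates an edge $uv$ of $G[U]$. Then $f^*$ vanishes wherever $\psi_{e_{uv}}=-1$, again by Lemma~\ref{lem:colour}, and Lemma~\ref{lem:L}(b) gives $L(f^*)=0$. Hence $y\in\SoS_r(G,H)$. \qed

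\section{Rank bounds for Schrijver graphs}

A subset of $\Z_n$ is \emph{stable} if it contains no two consecutive residues. The Schrijver graph $G_{k,t}$ has as vertices the stable $k$-subsets of $\Z_{2k+t}$, and two of them are adjacent if they are disjoint. Schrijver's theorem~\cite{Schr} states that
$$\chi(G_{k,t})=t+2\qquad\text{for all }k,t\ge1.$$
The graph has at most $2(k+1)^t$ vertices and odd girth greater than $2k/t$ (Lemma~\ref{lem:basic} in the appendix).

\begin{theorem}\label{thm:schrijver}
There is an absolute constant $c>0$ such that, for all $k,t\ge2$,
$$\frac{c\,k}{t^3\log^3k}\ \le\ \rho(G_{k,t},K_3)\ \le\ k+3.$$
Moreover, $\rho(G_{k,t},H)\ge ck/(\ell\,t^3\log^3k)$ for every graph $H$ that contains a cycle of odd length $\ell$.
\end{theorem}

The choice $H=K_{t+1}$ bounds the SoS degree of Schrijver's theorem itself. The choice $t=2$ gives graphs of odd girth $g>k$ and rank at most $g+2$, so Theorem~\ref{thm:main} is tight up to the factor $\log^3N$.

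\begin{proof}\leavevmode
\paragraph*{The upper bound.}
We use the classical winding number of a $3$-colouring, which explains why non-bipartite quadrangulations of the projective plane are not $3$-colourable~\cite{You}. It reduces the problem to the fact that an odd number of signs cannot sum to zero. This is the parity obstruction whose SoS degree is studied in~\cite{GriK,Lau}.

Since $G_{k,2}$ is a subgraph of $G_{k,t}$, we may take $t=2$. For $a\in\Z_{2k+2}$ and $0\le j\le k$, consider the stable $k$-set
$$u(a,j)=(a-j)+\big(\{2,4,\dots,2j\}\cup\{2j+3,2j+5,\dots,2k+1\}\big).$$
These vertices satisfy the following relations.
\begin{enumerate}
\item[(i)] $u(a,j)$ is adjacent to $u(a+1,j)$, because a stable set is disjoint from its shift by one.
\item[(ii)] For $j<k$, $u(a,j)$ is adjacent to $u(a,j+1)$, because the latter equals
$$(a-j)+\big(\{1,3,\dots,2j+1\}\cup\{2j+4,2j+6,\dots,2k\}\big).$$
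\item[(iii)] $u(a+k+1,k-j)=u(a,j)$, because the left side equals
$$(a-j)+\big(\{2j+3,2j+5,\dots,2k+1\}\cup\{2k+4,2k+6,\dots,2k+2+2j\}\big).$$
\item[(iv)] $u(a,0)$ is adjacent to $u(a',0)$ whenever $a-a'$ is odd, because all elements of $u(a,0)$ have the parity of $a+1$.
\end{enumerate}

Identify a walk with the formal sum of its oriented edges, where reversing an edge changes its sign. Let $\mathcal W$ be the real span of the closed walks of length $4$. Consider the walks
$$Q=\big(u(0,j)\big)_{j=0}^{k},\qquad W_0=\big(u(a,0)\big)_{a=0}^{k+1},\qquad W_1=\big(u(a,0)\big)_{a=k+1}^{2k+2}.$$
By (i) and (ii), every unit square of the grid $0\le a\le k+1$, $0\le j\le k$ gives a closed walk of length $4$. By (iii), the side $a=k+1$ of this grid is $-Q$ and the side $j=k$ is $W_1$. Adding up all the squares, we obtain
$$W_0-W_1-2Q\in\mathcal W.$$
By (iv), the vertices $u(0,0),u(2i-1,0),u(2i,0),u(2i+1,0)$ form a closed walk for each $i=1,\dots,k$. These walks add up to $W_0+W_1$, so $W_0+W_1\in\mathcal W$. It follows that $P=Q+W_1$ lies in $\mathcal W$. Since $u(0,k)=u(k+1,0)$, the walk $P$ is closed, and it has odd length $2k+1$.

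Take the colours to be $\Z_3$. For an assignment $\sigma$ and an edge oriented from $u$ to $v$, let $\omega_\sigma(uv)\in\{-1,0,1\}$ be congruent to $\sigma(v)-\sigma(u)$. Extend $\omega_\sigma$ linearly. If $\sigma$ is proper on the vertices of a closed walk $D$, then $\omega_\sigma(D)$ is a sum of signs, one for each step, and is divisible by $3$. So it is zero if $D$ has length $4$, and nonzero if $D=P$.

Suppose that $y\in\SoS_{k+3}(G_{k,2},K_3)$. Let $f(\sigma)=1/\omega_\sigma(P)$ if $\omega_\sigma(P)\ne0$, and $f(\sigma)=0$ otherwise. Applying~\eqref{eq:con} to $f(\sigma)\omega_\sigma(P)-1$ and using~\eqref{eq:sum}, we get
$$\sum_\sigma y_\sigma f(\sigma)\,\omega_\sigma(P)=1.$$
For a closed walk $D$ of length $4$, the function $f(\sigma)\omega_\sigma(D)$ depends on at most $2k+5$ vertices and vanishes when $\sigma$ is proper on them. So~\eqref{eq:con} gives $\sum_\sigma y_\sigma f(\sigma)\omega_\sigma(D)=0$. Since $P\in\mathcal W$, this is a contradiction.

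\paragraph*{The lower bound.}
Let $\rho=\rho(G_{k,t},H)$. We may assume that $\rho\le k$, so that $\log(2\rho)\le2\log k$. The number $N$ of vertices satisfies $\log N\le\log2+t\log(k+1)\le3t\log k$. By Theorem~\ref{thm:main}, condition~\eqref{eq:girth} fails for $r=\rho$. Hence
$$\frac{2k}t<C\,\ell\,\rho\cdot2\log k\cdot9t^2\log^2k,$$
that is, $\rho>k/(9C\ell\,t^3\log^3k)$. Both lower bounds follow with $c=1/(27C)$.
\end{proof}

Choosing $k$ and $t$ in terms of the level gives the integrality gaps.

\begin{corollary}\label{cor:gap}
Fix a non-bipartite graph $H$, for example $K_3$.
\begin{enumerate}
\item[(a)] For all large $N$ and all $1\le r\le N^{1/3}$, there is a Schrijver graph $G$ with at most $N$ vertices such that $\SoS_r(G,H)\ne\emptyset$ and
$$\chi(G)=\Omega\left(\frac{\log N}{\log r+\log\log N}\right).$$
\item[(b)] For every fixed $q\ge3$ and infinitely many $N$, there is a graph $G$ with $N$ vertices, $\chi(G)=q+1$ and $\rho(G,H)=\Omega\big(N^{1/(q-1)}/\log^3N\big)$.
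\end{enumerate}
\end{corollary}
\begin{proof}
Let $H$ contain a cycle of odd length $\ell$. For (a), take $G=G_{k,t}$ with
$$k=\left\lceil\frac{2\ell r\log^3N}c\right\rceil,\qquad t=\left\lfloor\frac{\log(N/2)}{\log(k+1)}\right\rfloor.$$
For large $N$ we have $t\ge2$, and $G$ has at most $2(k+1)^t\le N$ vertices. Since $t\log k\le\log N$, Theorem~\ref{thm:schrijver} gives $\rho(G,H)\ge2r$. Finally, $\chi(G)=t+2$ and $\log(k+1)=O(\log r+\log\log N)$. For (b), take $t=q-1$ and let $k$ grow.
\end{proof}

\textbf{Open questions.} Theorem~\ref{thm:main} cannot give a larger gap than Corollary~\ref{cor:gap}(a) does at constant levels. By a result of Kierstead, Szemer\'edi and Trotter~\cite{KST}, graphs of odd girth at least $\log^2N$ have chromatic number $O(\log N/\log\log N)$. Whether every constant level has a polynomial gap for $3$-colouring remains open.

Some loss in terms of $N$ is necessary in~\eqref{eq:girth}. The non-bipartite $18$-regular Ramanujan graphs of~\cite{LPS} have girth $\Omega(\log N)$ and least eigenvalue at least $-2\sqrt{17}>-9$. By Hoffman's bound, the first level already refutes their $3$-colourability. We do not know whether odd girth $C(r+\log N)$ suffices for $H=K_3$. Our argument also leaves open the SoS rank of the full Kneser graphs, whose odd girth is only $O(\log N)$.

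\appendix
\section{Proofs of the standard facts}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:mpx}]
If $v$ is assigned to $c$, then $sX_c-d(v,c)\ge sX_v\ge0$. So $d(v,c)\le sX_c$, and the first claim follows from the triangle inequality.

For the second claim put $Y_c=sX_c-d(v,c)$ and $Y_c^*=\max_{c'\ne c}Y_{c'}$. If some vertex of $B(v,w)$ is assigned to $c$, then $Y_c\ge Y_c^*-2w$. For all real $a$ and all $\delta\ge0$ we have $\Pr[X_c\ge a-\delta]\le e^\delta\Pr[X_c\ge a]$. Since $Y_c^*$ is independent of $X_c$, it follows that
$$\sum_c\Pr[Y_c\ge Y_c^*-2w]\le e^{2w/s}\sum_c\Pr[Y_c\ge Y_c^*]=e^{2w/s}.$$
The last equality holds because the maximum is almost surely attained by exactly one $c$.
\end{proof}

\begin{lemma}\label{lem:basic}
The graph $G_{k,t}$ has at most $2(k+1)^t$ vertices and odd girth greater than $2k/t$.
\end{lemma}
\begin{proof}
The stable $k$-subsets of $\Z_{2k+t}$ that avoid $0$ are the stable $k$-subsets of a path with $2k+t-1$ vertices, and there are $\binom{k+t}k$ of these. Shifting by one maps the stable sets that contain $0$ injectively to those that avoid it. So the number of vertices is at most
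$$2\binom{k+t}t=2\prod_{i=1}^t\frac{k+i}i\le2(k+1)^t.$$
On a cycle of length $2a+1$ in $G_{k,t}$, each residue belongs to at most $a$ of the sets. Hence $(2a+1)k\le a(2k+t)$, which gives $a\ge k/t$.
\end{proof}

\end{document}
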